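\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tb}{\widetilde{\beta}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\KL}{KL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Torsion of nearly maximal size in dense random flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost every flag complex has nearly as much torsion in its homology as its number of faces allows. For fixed $p\in(0,1)$, the torsion subgroup of the integral homology of the random flag complex $X(n,p)$ has order $\exp(n^{(1/2+o(1))\log_{1/p}n})$ with high probability. Every cyclic group of order at most $\exp((\log n)^{0.01})$ occurs as a direct summand, with quasipolynomial multiplicity, in each of $\Omega(\log\log n)$ consecutive degrees. The main tool is an inequality, valid over every field, for the amount of homology that persists from a random induced subcomplex.
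\end{abstract}

\section{Introduction}

A simplicial complex on few vertices can have an enormous torsion group in its homology. The basic result on this phenomenon is due to Kalai.

\begin{theorem}[Kalai \cite{Kalai}]
For fixed $d\geq2$, the largest order of the torsion subgroup of $H_{d-1}(X)$, over all simplicial complexes $X$ on $n$ vertices, is $\exp(\Theta(n^d))$.
\end{theorem}

In random complexes of Erd\H{o}s--R\'enyi type, torsion has been much harder to find. Experiments in the Linial--Meshulam model \cite{LM} detect it during a very short \emph{torsion burst} \cite{KLNP}, and {\L}uczak and Peled \cite{LuP} conjectured that it is absent away from one critical density.

Our subject is the random flag complex $X(n,p)$ of Kahle \cite{K09}, whose faces are the cliques of the random graph $G(n,p)$. For fixed $d\geq3$ and $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$, Kahle \cite{K14} proved that with high probability its reduced rational homology lies in degree $d$ alone, and he conjectured that it is homotopy equivalent to a bouquet of $d$-spheres. See \cite{Bouquet} for recent work on the integral question. Newman \cite{N21} studied the boundary case $p=cn^{-1/d}$ and showed that for small $c$ the $d$th homology is freely generated by a Poisson number of cross-polytopes. He pointed out that the experiments of \cite{KLNP} had found no torsion at all in $X(n,p)$, and raised the possibility that a torsion burst would be seen on more vertices.

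We study torsion for constant $p$. This includes $p=1/2$, the uniform distribution on flag complexes with $n$ labeled vertices. In this regime huge torsion is present with high probability, without any tuning of the parameters. Write $T(X)$ for the torsion subgroup of $\bigoplus_iH_i(X;\Z)$.

\begin{theorem}\label{thm:size}
Fix $p\in(0,1)$. With high probability $X\sim X(n,p)$ satisfies
\[|T(X)|=\exp\left(n^{(1/2+o(1))\log_{1/p}n}\right).\]
\end{theorem}

Throughout the paper we set
\[\Phi=\tfrac12\log n\,\log_{1/p}n.\]
The complex has $e^{(1+o(1))\Phi}$ faces, and Theorem~\ref{thm:size} says that $\log|T(X)|=e^{(1+o(1))\Phi}$ as well. By Hadamard's inequality no complex with this many faces can do better, apart from the $o(1)$ term.

The lower bound comes from a more precise statement, which also tells us which groups occur and in which degrees.

\begin{theorem}\label{thm:main}
Fix $p,\epsilon\in(0,1)$. There is a constant $C$ such that with high probability $X\sim X(n,p)$ has the following property. Let $k$ be any integer with
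\begin{equation}\label{eq:range}
(\log n)^{1.99}\leq np^k\leq(1-\epsilon)\Phi,
\end{equation}
and let $M=\left\lceil\exp\left(\Phi-np^k-C(\log n)^{1.99}\right)\right\rceil$. Then
\begin{enumerate}
\item $\Z^M$ is a direct summand of $H_{k-1}(X;\Z)$, and
\item $(\Z/q\Z)^M$ is a direct summand of $H_{k+1}(X;\Z)$ for every integer $2\leq q\leq\exp((\log n)^{0.01})$.
\end{enumerate}
\end{theorem}

There are $\Omega(\log\log n)$ values of $k$ satisfying \eqref{eq:range}. So almost every flag complex fails to be a bouquet of spheres, and even its rational homology is spread over an unbounded number of degrees. The upper limit in \eqref{eq:range} is the threshold for maximal cliques of size $k$: if $np^k\geq(1+\epsilon)\Phi$ then a first moment computation shows that with high probability there are none.

The closest earlier work is that of Booms-Peot, Erman, and Yang \cite{BEY}, who find prescribed torsion in \emph{induced subcomplexes} of $X(n,p)$. Such classes need not survive in the whole complex. We know of no published result that produces torsion in $X(n,p)$ itself with high probability.

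To make torsion survive we need strong bounds on Betti numbers in positive characteristic, where the spectral method of \cite{K14} is not available. It is convenient to state them for the complex $X_t=X(\nu,p)$, where the number of vertices $\nu$ is Poisson with mean $t$.

\begin{theorem}\label{thm:betti}
Fix $p\in(0,1)$. There are constants $c,x_0>0$ such that the following holds over every field $\F$. If $j\geq0$, $x=tp^j/(j+1)\geq x_0$, and $j\leq x^2$, then
\[\E\dim\tH_{j-1}(X_t;\F)\leq\frac{t^j}{j!}\,p^{\binom j2}\exp\left(-c\,x\min\{j+1,\,x^{1/20}\}\right).\]
\end{theorem}

The factor in front of the exponential is the expected number of $(j-1)$-dimensional faces. We have not tried to optimize the numerical exponents in Theorems~\ref{thm:main} and~\ref{thm:betti}. The last section discusses what remains open, including Newman's question in fixed dimension.

\section{Background}\label{sec:background}

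All complexes contain the empty face. We use augmented chain complexes $\tC$, reduced homology $\tH$, and reduced Betti numbers $\tb$. Thus $\tH_{-1}(K)\neq0$ exactly when $K$ has no vertices. Unless stated otherwise, coefficients are in a field $\F$. Constants may depend on $p$ and $\epsilon$ but never on $\F$.

We write $K[W]$ for the subcomplex induced on a vertex set $W$. The set of common neighbors of a vertex set $\tau$ is $N(\tau)$, and $N(\emptyset)$ is the set of all vertices. In a flag complex $X$ the link of a face $\tau$ is $X[N(\tau)]$. We will use the following standard bound several times.

\begin{lemma}\label{lem:filter}
If the vertex set of a complex $K$ is partitioned as $S\sqcup T$, then
\[\tb_i(K)\leq\sum_{\tau\in K[S]}\tb_{i-|\tau|}\big(\lk_K(\tau)[T]\big).\]
\end{lemma}
\begin{proof}
Filter $\tC(K)$ by the number of vertices that a face has in $S$. The $s$th quotient is the direct sum, over $\tau\in K[S]$ with $|\tau|=s$, of the complexes $\tC(\lk_K(\tau)[T])$ shifted up by $s$. Betti numbers are subadditive in short exact sequences.
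\end{proof}

The next lemma is a form of a result of Meshulam \cite{Mes}; see also \cite{K09}.

\begin{lemma}\label{lem:cone}
Let $X$ be a flag complex in which $N(S)\neq\emptyset$ for every set $S$ of at most $2j$ vertices. Then $\tH_{j-1}(X)=0$.
\end{lemma}
\begin{proof}
We show by induction on $i\geq0$ that $\tH_{i-1}(X[N(S)])=0$ whenever $|S|+2i\leq2j$. For $i=0$ this is the hypothesis. For $i\geq1$ choose $v\in N(S)$ and apply Lemma~\ref{lem:filter} to $X[N(S)]$ with $T=\{v\}\cup N(S\cup\{v\})$. The empty face contributes nothing because $X[T]$ is a cone. A nonempty face $\tau\subseteq N(S)\setminus T$ contributes $\tb_{i-|\tau|-1}(X[N(S\cup\{v\}\cup\tau)])$. This is zero by induction if $|\tau|\leq i$, and trivially if $|\tau|>i$.
\end{proof}

If $X$ is a flag complex and $v\notin W$, then the long exact sequence of the pair $(X[W\cup\{v\}],X[W])$ takes the form
\begin{equation}\label{eq:les}
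\cdots\to\tH_{i}(X[W\cap N(v)])\to\tH_{i}(X[W])\to\tH_{i}(X[W\cup\{v\}])\xrightarrow{\ \partial\ }\tH_{i-1}(X[W\cap N(v)])\to\cdots.
\end{equation}
It is natural with respect to inclusions of the sets $W$.

We couple the complexes $X_t$ by letting vertices arrive at the times of a Poisson process of rate one. Keeping each vertex of $X_t$ independently with probability $\theta$ gives a pair distributed as $X_{\theta t}\subseteq X_t$. We also use the Mecke formula \cite{LP}. It says that the expectation of a sum over all $s$-sets $S$ of vertices of $X_t$ is $t^s/s!$ times the expected value of the summand when $S$ consists of $s$ new random vertices added to $X_t$.

The natural parameter for $\tH_{j-1}(X_t)$ is $y=tp^j$, the expected number of common neighbors of $j$ given vertices. It does not change when we pass to the link of a vertex and lower $j$ by one. For $j\geq0$ define
\begin{align*}
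\phi_j(y)&=\PP\big(\tH_{j-1}(X_{yp^{-j}})\neq0\big),\\
B_j(y)&=p^{\binom{j+1}2}\,\E\,\tb_{j-1}(X_{yp^{-j}}),\\
\Delta_j(y)&=p^{\binom{j+1}2}\,\E\rk\big(\tH_{j-1}(X_{yp^{-j}})\to\tH_{j-1}(X_{yp^{-j-1}})\big).
\end{align*}
The expected number of $j$-cliques in $X_{yp^{-j}}$ is $p^{-\binom{j+1}2}y^j/j!$, so
\[0\leq\Delta_j(y)\leq B_j(y)\leq y^j/j!.\]
A Poisson variable $\nu$ of mean $t$ has $\E\nu^{2j}\leq(t+2j)^{2j}$. Hence the Markov and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:compare}
p^{j^2}\phi_j(y)\leq B_j(y)\leq(2yp^{-j})^j\,\phi_j(y)^{1/2}\qquad(y\geq2j).
\end{equation}
Finally, the derivative of $\E\,\tb_{j-1}(X_t)$ in $t$ is the expected change caused by one new vertex. By \eqref{eq:les}, this change is at most the dimension of $\tH_{j-2}$ of the new link, minus the rank of the map from $\tH_{j-1}$ of the link to $\tH_{j-1}(X_t)$. In our normalization this says
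\begin{equation}\label{eq:ode}
B_j'(y)\leq B_{j-1}(y)-p^{-j}\Delta_j(py)\qquad(j\geq1).
\end{equation}

\section{Overview of the proof}\label{sec:overview}

Suppose that a $k$-clique $\sigma$ of $X$ has link $L$. Collapsing all faces that do not contain $\sigma$ gives a map from $X$ to the $k$-fold suspension of $L$. When $L=\{\emptyset\}$ this is the cocycle of an isolated face, familiar from \cite{LM,K14}. In the range \eqref{eq:range} any small flag complex $L$ occurs as the link of many $k$-cliques. The difficulty is to show that these maps split, so that the homology of $L$ appears in $X$. The following lemma does this after localizing at a prime.

\begin{lemma}\label{lem:links}
Fix $p,\epsilon\in(0,1)$. There is a constant $C$ such that the following holds for all large $n$. Let $k$ and $M$ be as in Theorem~\ref{thm:main}, let $\ell$ be a prime, and let $L$ be a flag complex of dimension at most $2$ on $m\leq(\log n)^{0.02}$ vertices, possibly $L=\{\emptyset\}$. Then with probability at least $1-\exp(-\sqrt{\log n})$, the module $\tH_i(L;\Z_{(\ell)})^M$ is a direct summand of $\tH_{i+k}(X(n,p);\Z_{(\ell)})$ for every $i$.
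\end{lemma}

The obstructions to splitting lie in the homology of the rest of the complex, and one would like to argue that the special cliques outnumber them. But only a fraction of about $\exp(-np^k)$ of all $k$-cliques are special, which is far too few for Theorem~\ref{thm:betti} to help. We therefore expose the graph in two rounds. In the first round some pairs are hidden, in such a way that \emph{every} $k$-clique in a chosen $k$-partite subgraph has link $L$, while smaller faces still have large random links. Theorem~\ref{thm:betti} then shows that almost all of these cliques split off. In the second round we reveal the remaining pairs, and the expected proportion of the cliques keep the link $L$. This is done in Section~\ref{sec:split}.

Theorem~\ref{thm:betti} is proved in Sections~\ref{sec:persist} and~\ref{sec:betti}. By \eqref{eq:ode}, homology is destroyed quickly if enough of it is supported on the neighborhood of a random new vertex. The idea of reducing the dimension of a homology group by fresh randomness comes from Hoffman, Kahle, and Paquette \cite{HKP}, who add one face at a time. Here there are only $n$ vertices and quasipolynomially many faces, so each vertex must destroy a definite fraction of the homology. Lemma~\ref{lem:abel} provides this.

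We first deduce the main theorems from Lemma~\ref{lem:links}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part (1) take $L=\{\emptyset\}$, $i=-1$, and $\ell=2$.

For part (2) it suffices, by primary decomposition, to treat prime powers $q=\ell^e$. We use the usual repeated doubling construction; see \cite{N19,Moore} for more economical complexes. Write $q=\sum_{i\in I}2^i$ and $r=\max I$. The presentation
\[\Big\langle g_0,\dots,g_r\ \Big|\ g_{i+1}=g_i^2\ (0\leq i<r),\ \prod_{i\in I}g_i=1\Big\rangle\]
has total length $O(\log q)$ and abelianization $\Z/q\Z$. Three barycentric subdivisions of its presentation complex give a $2$-dimensional flag complex $L$ with $H_1(L;\Z)=\Z/q\Z$ and $O(\log q)\leq(\log n)^{0.02}$ vertices. Lemma~\ref{lem:links} shows that $(\Z/q\Z)^M$ is a summand of $H_{k+1}(X;\Z_{(\ell)})$, and hence of $H_{k+1}(X;\Z)$.

There are at most $\exp(2(\log n)^{0.01})$ pairs $(k,q)$, so a union bound finishes the proof.
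\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Apply Theorem~\ref{thm:main} with $q=2$ and the largest $k$ satisfying \eqref{eq:range}. Then $np^k=O((\log n)^{1.99})$, so $\log|T(X)|\geq e^{(1-o(1))\Phi}$.

For the upper bound we argue as in \cite{Kalai}. Let $r$ be the rank of the boundary matrix $\partial_{i+1}$. The order of the torsion subgroup of $H_i(X;\Z)$ is the greatest common divisor of its $r\times r$ minors. Each column has norm at most $\sqrt n$, so by Hadamard's inequality this order is at most $n^{r/2}$. Thus $\log|T(X)|$ is at most $\log n$ times the number of faces of $X$. The expected number of faces is at most $\sum_jn^jp^{\binom j2}=e^{\Phi+O(\log n)}$, and Markov's inequality completes the proof.
\end{proof}

\section{Persistence from random subcomplexes}\label{sec:persist}

Let $X$ be a finite flag complex and $\pi$ a linear map defined on $\tH_{j-1}(X)$. For a vertex set $W$ write $\rk\pi|_W$ for the rank of the composition of $\pi$ with $\tH_{j-1}(X[W])\to\tH_{j-1}(X)$. For $\theta,\alpha\in[0,1]$ put
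\[e_j(X,\theta,\alpha)=\max_\pi\big(\alpha\rk\pi-\E\rk\pi|_W\big),\]
where $W$ contains each vertex independently with probability $\theta$. So every quotient of $\tH_{j-1}(X)$ receives on average at least an $\alpha$ fraction of its dimension from $X[W]$, up to an additive error $e_j(X,\theta,\alpha)$.

Fix an integer $J\geq1$ and reals $a,h>0$. For $r\geq0$ let
\[a_r=a+rh,\qquad F_r(y)=\frac{(y-a)^r}{r!}.\]
The fractions $\alpha$ will be ratios of values of the Abel polynomials
\[A_0(y)=1,\qquad A_r(y)=F_r(y)-hF_{r-1}(y)=\frac{(y-a_r)(y-a)^{r-1}}{r!}\quad(r\geq1).\]
For $r\geq1$ they satisfy $A_r'=A_{r-1}$ and $A_r(a_r)=0$. For $j=J+r$ and $a_r<s\leq y$ define
\[E_j(s,y)=p^{\binom{j+1}2}\,\E\,e_j\!\left(X_{yp^{-j}},\ \frac sy,\ \frac{A_r(s)}{A_r(y)}\right).\]
Clearly $E_J(s,y)\leq B_J(y)$. Taking $\pi$ to be the identity gives
\begin{equation}\label{eq:death}
\Delta_j(py)\geq\frac{A_r(py)}{A_r(y)}B_j(y)-E_j(py,y)\qquad(py>a_r).
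\end{equation}

\begin{lemma}\label{lem:abel}
For $r\geq1$, $j=J+r$, and $a_r<s\leq y$,
\[E_j(s,y)\leq\int_{a_r}^s\Big(\Delta_{j-1}(z)+\sup_{s\leq w\leq y}E_{j-1}(z,w)\Big)\,dz.\]
\end{lemma}
\begin{proof}
First fix a flag complex $X$ and a linear map $\pi$ on $\tH_{j-1}(X)$. Let $Q(W)$ be the image of $\tH_{j-1}(X[W])$ under $\pi$. For $v\notin W$ set
\[g_v(W)=\dim Q(W\cup\{v\})/Q(W),\qquad d_v(W)=\rk\big(\tH_{j-2}(X[W\cap N(v)])\to\tH_{j-2}(X[W])\big).\]
Let $K_v(W)\subseteq\tH_{j-2}(X[W\cap N(v)])$ be the image of $\partial$ in \eqref{eq:les}. By exactness it has codimension $d_v(W)$, and $\pi$ induces a surjection
\[\pi_W\colon K_v(W)\to Q(W\cup\{v\})/Q(W).\]

Given a set $W'$ not containing $v$, extend $\pi_{W'}$ to a linear map $\pi'$ on all of $\tH_{j-2}(X[W'\cap N(v)])$ with the same target. Then $\rk\pi'=g_v(W')$. If $W\subseteq W'$, then by naturality the map that $\pi'$ induces on $K_v(W)$ factors through $\pi_W$. Therefore
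\begin{equation}\label{eq:onevertex}
\rk\pi'|_{W\cap N(v)}\leq g_v(W)+d_v(W).
\end{equation}

Give the vertices independent uniform labels in $[0,y]$, and let $W_z$ be the set of vertices with label at most $z$. The polynomial $R(z)=\E\dim Q(W_z)$ has derivative
\[R'(z)=\frac1y\sum_v\E\,g_v(W_z\setminus\{v\}).\]
Let $a_r\leq z\leq w\leq y$ and $\alpha=A_{r-1}(z)/A_{r-1}(w)$. Apply \eqref{eq:onevertex} with $W=W_z\setminus\{v\}$ and $W'=W_w\setminus\{v\}$. The map $\pi'$ depends only on $v$ and $W'$, and given $W'$ the set $W$ contains each of its elements independently with probability $z/w$. So the definition of $e_{j-1}$ gives
\[\alpha R'(w)-R'(z)\leq\eta(z,w):=\frac1y\sum_v\E\Big[d_v(W_z\setminus\{v\})+e_{j-1}\big(X[W_w\cap N(v)],z/w,\alpha\big)\Big].\]
Multiply by $A_{r-1}(w)$ and integrate over $z\in[a_r,s]$ and $w\in[s,y]$. The left side becomes
\[A_r(s)\big(R(y)-R(s)\big)-\big(A_r(y)-A_r(s)\big)\big(R(s)-R(a_r)\big)\ \geq\ A_r(s)R(y)-A_r(y)R(s).\]
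Since $R(y)=\rk\pi$ and $\eta$ does not depend on $\pi$, we obtain
\[e_j\!\left(X,\frac sy,\frac{A_r(s)}{A_r(y)}\right)\leq\int_{a_r}^s\int_s^y\frac{A_{r-1}(w)}{A_r(y)}\,\eta(z,w)\,dw\,dz.\]

Now let $X=X_{yp^{-j}}$. By the Mecke formula and thinning,
\[p^{\binom{j+1}2}\,\E\,\eta(z,w)=\Delta_{j-1}(z)+E_{j-1}(z,w),\]
where we used $\binom{j+1}2-j=\binom j2$. The lemma follows because $\int_s^yA_{r-1}(w)\,dw\leq A_r(y)$.
\end{proof}

We use this to carry a bound on Betti numbers from one degree to much higher degrees, while the parameter $y$ grows only linearly with the degree. Put $\Lambda=\max\{1,2/\log(1/p)\}$ and $C_0=2\Lambda/p$.

\begin{lemma}\label{lem:propagate}
Let $1\leq J\leq k$ be integers, and let $J\leq a\leq Y$ and $\varepsilon>0$ be reals. Suppose that
\[p^{-J/2}\geq10k^2,\qquad\varepsilon\geq(eY)^Je^{-a},\qquad\text{and}\qquad B_J(y)\leq\varepsilon\ \text{ for all }y\in[a,Y].\]
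Then $B_j(y)\leq10k\varepsilon\,y^j/j!$ whenever $J\leq j\leq k$ and $C_0aj/J\leq y\leq Y$.
\end{lemma}
\begin{proof}
Use the notation above with $h=\Lambda a/J\geq1$. For $r\geq1$ and $s\geq a_r$ we have
\begin{equation}\label{eq:loss}
\frac{s^r/r!}{F_r(s)}\leq\Big(1+\frac a{rh}\Big)^r\leq e^{J/\Lambda}\leq\min\{e^J,p^{-J/2}\}.
\end{equation}
Let $\theta_0=1$ and $\theta_r=1/k$ for $r\geq1$. We prove the following three statements by induction on $r$, for $0\leq r\leq k-J$ and $j=J+r$:
\begin{align}
E_j(s,y)&\leq\Big(1+\sum_{i<r}\theta_i\Big)\varepsilon F_r(s)&&\text{for }a_r<s\leq pY,\ s\leq y\leq Y,\label{eq:indE}\\
B_j(y)&\leq10k\varepsilon F_r(y)&&\text{for }a_{r+1}/p\leq y\leq Y,\label{eq:indB}\\
\int_{a_{r+1}}^s\Delta_j(z)\,dz&\leq\theta_r\varepsilon F_{r+1}(s)&&\text{for }a_{r+1}\leq s\leq pY.\label{eq:indD}
\end{align}
For $r=0$ all three follow from $B_J\leq\varepsilon$. Let $r\geq1$. Then \eqref{eq:indE} follows from Lemma~\ref{lem:abel} together with \eqref{eq:indE} and \eqref{eq:indD} for $r-1$. Note that its right side is at most $3\varepsilon F_r(s)$.

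To prove \eqref{eq:indB}, let $y_0=(a_r+h/2)/p$. We may assume $y_0\leq Y$. For $y_0\leq y\leq Y$ we have
\[\frac{F_r(py)}{A_r(py)}=\frac{py-a}{py-a_r}\leq2r+1\leq2k\qquad\text{and}\qquad A_r(y)\leq F_r(y)\leq\frac{y^r}{r!}.\]
Write $\alpha=A_r(py)/A_r(y)$. By \eqref{eq:loss} and \eqref{eq:indE} we get
\[p^{-j}\alpha\geq\frac{p^{-j}\,p^{r+J/2}}{2k}=\frac{p^{-J/2}}{2k}\geq5k\qquad\text{and}\qquad\frac{E_j(py,y)}\alpha\leq6k\varepsilon F_r(y).\]
As $\Delta_j\geq0$, inequality \eqref{eq:death} now gives
\[p^{-j}\Delta_j(py)\geq5k\big(B_j(y)-6k\varepsilon F_r(y)\big).\]
By induction, $B_{j-1}\leq10k\varepsilon F_r'$ on $[y_0,Y]$. So by \eqref{eq:ode} the function
\[Z(y)=B_j(y)-10k\varepsilon F_r(y)+4k\varepsilon F_r(y_0)\]
satisfies $Z'\leq-5kZ$ on this interval. By \eqref{eq:loss},
\[Z(y_0)\leq B_j(y_0)\leq Y^Jy_0^r/r!\leq(eY)^JF_r(y_0).\]
If $y\geq a_{r+1}/p$, then $5k(y-y_0)\geq kh\geq a$. Hence $Z(y)\leq(eY)^Je^{-a}F_r(y_0)\leq\varepsilon F_r(y_0)$, which implies \eqref{eq:indB}.

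To prove \eqref{eq:indD}, integrate \eqref{eq:ode} from $a_{r+1}/p$ to $s/p$. Using \eqref{eq:indB} for $r$ and $r-1$, and then \eqref{eq:loss}, we find
\[\int_{a_{r+1}}^s\Delta_j(z)\,dz\leq p^{j}\Big(B_j(a_{r+1}/p)+\int_{a_{r+1}/p}^{s/p}B_{j-1}(y)\,dy\Big)\leq10k\varepsilon\,p^jF_r(s/p)\leq10k\varepsilon\,p^{J/2}F_r(s).\]
Here $10kp^{J/2}\leq1/k$, and $F_r(s)\leq F_{r+1}(s)$ because $s-a\geq r+1$. This completes the induction.

Finally, $a_{r+1}/p\leq(j+1)h/p\leq C_0aj/J$. For $y\geq C_0aj/J$ we have $y\geq j$, so $F_r(y)\leq y^r/r!\leq y^j/j!$. Thus \eqref{eq:indB} gives the lemma.
\end{proof}

\section{Betti numbers below the critical degree}\label{sec:betti}

Here we prove Theorem~\ref{thm:betti}. The quality of the bound in Lemma~\ref{lem:propagate} is decided by the starting degree $J$, and we need to start from a degree that is a power of $y$. We first reach such degrees with a weak probability estimate, and then improve the estimate.

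\begin{lemma}\label{lem:weak}
For all large $y$ and all $0\leq j\leq y^{0.1}$ we have $\phi_j(y)\leq\exp(-y^{0.6})$.
\end{lemma}
\begin{proof}
Let $J_0=\lfloor0.1\log_{1/p}y\rfloor$ and $J_1=\lceil(\log y)^2\rceil$. For $j\leq J_0$ and $y^{0.75}\leq z\leq y$, put $t=zp^{-j}$. Lemma~\ref{lem:cone} and the Mecke formula give
\[\phi_j(z)\leq\sum_{s\leq2j}\frac{t^s}{s!}e^{-tp^s}\leq e\,t^{2j}e^{-zp^j}\leq\exp\big(-y^{0.65}+O(\log^2y)\big).\]
So $B_j(z)\leq\exp(-y^{0.64})$ by \eqref{eq:compare}.

Apply Lemma~\ref{lem:propagate} with $J=J_0$, $k=J_1$, $a=y^{0.75}$, $Y=y$, and $\varepsilon=\exp(-y^{0.64})$. It shows that $B_j(z)\leq\exp(-y^{0.63})$ for $J_0\leq j\leq J_1$ and $y^{0.8}\leq z\leq y$.

Apply it again with $J=J_1$, $k=\lfloor y^{0.1}\rfloor$, $a=y^{0.8}$, $Y=y$, and $\varepsilon=\exp(-y^{0.63})$. We conclude that $B_j(y)\leq\exp(-y^{0.62})$ for all $j\leq y^{0.1}$, and the lemma follows from \eqref{eq:compare}.
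\end{proof}

The improvement uses Shearer's inequality \cite{CGFS} in its relative entropy form; see \cite{MT}. Let $\PP$ be a product measure on a finite product space, and let $\PP'$ be any probability measure on that space. If a random set $I$ of coordinates contains each coordinate with probability at most $\theta$, then the marginals on $I$ satisfy
\begin{equation}\label{eq:shearer}
\E_I\KL(\PP'_I\,\|\,\PP_I)\leq\theta\KL(\PP'\,\|\,\PP).
\end{equation}

\begin{lemma}\label{lem:strong}
For all large $y$ and all $0\leq j\leq y^{1/20}$ we have $B_j(y)\leq e^{-y/3}$.
\end{lemma}
\begin{proof}
Let $j\geq1$, $t=yp^{-j}$, $\gamma=y^{0.36}$, and $w=\lceil6y/\gamma\rceil$. Note that $\log t=O(y^{0.05})$. We first show that, with very high probability, $\tH_{j-1}(X_t)$ can be made to vanish by deleting at most $jw$ vertices.

Call a flag complex $K$ \emph{good} if for each $0\leq i\leq j$, a set $W$ containing each vertex independently with probability $p^i$ satisfies
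\[\PP\big(\tH_{j-i-1}(K[W])\neq0\big)\leq e^{-\gamma/2}.\]
The case $i=0$ says that $\tH_{j-1}(K)=0$. Lemma~\ref{lem:weak} gives $\phi_{j-i}(y^{0.6})\leq e^{-\gamma}$. So by Markov's inequality $X_{ty^{-0.4}}$ fails to be good with probability at most $(j+1)e^{-\gamma/2}$. This complex has at most $2ty^{-0.4}$ vertices with probability at least $1/2$. Hence there is an integer $b\leq2ty^{-0.4}$ such that
\begin{equation}\label{eq:block}
\PP\big(X(b,p)\text{ is not good}\big)\leq e^{-\gamma/3}.
\end{equation}

Fix an integer $\nu$ with $t/100\leq\nu\leq10t$, and let $X\sim X(\nu,p)$. Let $\mathcal F$ be the event that $\tH_{j-1}(X-S)\neq0$ for every set $S$ of at most $jw$ vertices. We claim that $\PP(\mathcal F)\leq e^{-y}$.

Fix a set $T$ of $b$ vertices and condition on a good value of $X[T]$. Call a set $\tau$ of between $1$ and $j$ vertices outside $T$ \emph{bad} if $\tH_{j-|\tau|-1}(X[N(\tau)\cap T])\neq0$. Each such set is bad with probability at most $e^{-\gamma/2}$, and these events are independent for pairwise disjoint sets. So the probability that there are $w$ pairwise disjoint bad sets is at most
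\[\big((\nu+1)^je^{-\gamma/2}\big)^w\leq e^{-\gamma w/3}\leq e^{-2y}.\]
Otherwise the union $S$ of a maximal disjoint family of bad sets has at most $jw$ vertices and meets every bad set. Then $\tH_{j-1}(X-S)=0$ by Lemma~\ref{lem:filter}. We have shown that for every $T$,
\[\PP\big(\mathcal F\text{ holds and }X[T]\text{ is good}\big)\leq e^{-2y}.\]

Suppose that $\PP(\mathcal F)>e^{-y}$, and let $\PP'$ be the law of the random graph conditioned on $\mathcal F$. Then $\KL(\PP'\|\PP)\leq y$, and under $\PP'$ each $X[T]$ fails to be good with probability at least $1/2$. By \eqref{eq:block}, the marginal of $\PP'$ on the pairs inside $T$ has relative entropy at least $\gamma/6-\log2$. A uniformly random $T$ contains any given pair with probability at most $(b/\nu)^2\leq200^2y^{-0.8}$. So \eqref{eq:shearer} gives $\gamma/6-\log2\leq200^2y^{0.2}$, which is false for large $y$. This proves the claim.

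We return to $X_t$. Its number of vertices lies outside $[t/100,10t]$ with probability at most $2e^{-0.9t}$. So except with probability $3e^{-0.9y}$, there is a set $S$ with $|S|\leq jw$ and $\tH_{j-1}(X_t-S)=0$. If in addition $\tH_{j-1}(X_t)\neq0$, then Lemma~\ref{lem:filter} gives a set $\tau\subseteq S$ with $1\leq|\tau|\leq j$ and
\[\tH_{j-|\tau|-1}\big(X_t[N(\tau)\setminus S]\big)\neq0.\]
By the Mecke formula, the expected number of pairs $(S,\tau)$ of the stated sizes with this last property is at most $\sum_{s\leq jw}\frac{(2t)^s}{s!}\max_{i<j}\phi_i(y)$. Since $jw\log t=O(y^{0.74})$, we obtain
\[\phi_j(y)\leq3e^{-0.9y}+\exp\big(O(y^{0.74})\big)\max_{i<j}\phi_i(y).\]
Starting from $\phi_0(y)=e^{-y}$, induction gives $\phi_j(y)\leq\exp(-0.9y+jy^{0.8})\leq e^{-0.8y}$. Now apply \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Let $y=tp^j=(j+1)x$ and $J=\lfloor x^{1/20}\rfloor$. We have to show that
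\[B_j(y)\leq\frac{y^j}{j!}\exp\big(-cx\min\{j+1,x^{1/20}\}\big).\]
For $j\leq J$ this follows from Lemma~\ref{lem:strong}, since $y^j/j!\geq1$.

For $J<j\leq x^2$ take $k=j$, $a=xJ/C_0$, $Y=y$, and $\varepsilon=e^{-a/3}$ in Lemma~\ref{lem:propagate}. For large $x$ we have $a\geq x$, so $B_J\leq\varepsilon$ on $[a,Y]$ by Lemma~\ref{lem:strong}. The other hypotheses hold because $k\leq x^2$ and $Y\leq2x^3$. As $C_0aj/J=xj\leq y$, we get $B_j(y)\leq10x^2e^{-a/3}y^j/j!$, which is enough.
\end{proof}

\section{Splitting off links}\label{sec:split}

In this section we prove Lemma~\ref{lem:links}. Let $G\sim G(n,p)$ and let $X$ be its flag complex. All estimates are uniform in $k$, $L$, and $\ell$. Put
\[D=np^k,\qquad\delta=(\log n)^{-0.01},\qquad\lambda=\frac{\delta n}k,\qquad u=\lfloor\lambda p^m\rfloor,\qquad\mu=u^kp^{\binom k2}.\]
By \eqref{eq:range} we have $k=\log_{1/p}n-O(\log\log n)$. Also $\log u=\log n-O((\log n)^{0.02})$, and therefore
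\begin{equation}\label{eq:mu}
\log\mu\geq\Phi-O\big((\log n)^{1.02}\big).
\end{equation}

Reserve three disjoint vertex sets, of sizes $\lceil\sqrt n\rceil$, $\lceil2\delta n\rceil$, and $\lfloor2\delta n\rfloor$, and make the following choices.
\begin{enumerate}
\item Expose the pairs inside the first set and find an induced copy of $L$ there. Call its vertex set $V(L)$.
\item Expose the pairs between $V(L)$ and the second set. Among the common neighbors of $V(L)$ in that set, choose disjoint sets $U_1,\dots,U_k$ of size $u$. Let $U$ be their union.
\item In the third set choose, independently of $G$, disjoint sets $V_1,\dots,V_k$ whose sizes are independent Poisson variables of mean $\lambda$. Let $V$ be their union.
\end{enumerate}
Disjoint $m$-sets induce $L$ independently, each with probability $n^{-o(1)}$. Together with Chernoff bounds, this shows that all three steps succeed except with probability $O(\exp(-n^{1/3}))$. We discard the event that a step fails, which can only decrease the expectation in Lemma~\ref{lem:obstruction} below. Note that $|U\cup V|\leq3\delta n$.

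Call a pair of vertices \emph{hidden} if, for some $i$, one of them is in $U_i$ and the other is in $U_i\cup V_i$. Let $G'$ be the subgraph of $G$ induced on $V(L)\cup U\cup V$ with all hidden pairs removed, and let $X'\subseteq X$ be its flag complex. Let $\Sigma$ be the set of $k$-cliques of $G'$ inside $U$. Each $\sigma\in\Sigma$ has exactly one vertex $\sigma_i$ in each $U_i$, so $\E|\Sigma|=\mu$. Every other vertex of $U\cup V$ forms a hidden pair with some $\sigma_i$. Hence
\[\lk_{X'}(\sigma)=L\qquad\text{for all }\sigma\in\Sigma.\]
Let $K\subseteq X'$ consist of the faces that contain no member of $\Sigma$, and put
\[\beta=\sum_{d=k-2}^{k+1}\tb_d(K;\F_\ell).\]

\begin{lemma}\label{lem:obstruction}
$\E\beta\leq\mu\exp(-(\log n)^{0.9})$.
\end{lemma}
\begin{proof}
Let $d=k-2+i$ with $0\leq i\leq3$. Apply Lemma~\ref{lem:filter} to $K$ with $S=V(L)\cup U$ and $T=V$. The faces of $K[S]$ are the sets $\rho\cup\tau$, where $\rho\in L$ and $\tau\subseteq U$ is a clique of $G'$ of size $k-s$ for some $1\leq s\leq k$. For given $s$, the expected number of such $\tau$ is
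\[\binom ksu^{k-s}p^{\binom{k-s}2}=\mu\binom ks(up^k)^{-s}p^{\binom{s+1}2}.\]

The complex $\lk_K(\rho\cup\tau)[V]$ is the flag complex on the common neighbors of $\rho\cup\tau$ in those $s$ sets $V_{i'}$ for which $\tau$ misses $U_{i'}$. It is independent of the edges inside $U$, and is distributed as $X_t$ with $t=s\lambda p^{k-s+|\rho|}$. We need its homology in degree $j-1$, where $j=s-1+i-|\rho|$, and we may assume that $j\geq0$. Since $|j+1-s|\leq3$, the parameter in Theorem~\ref{thm:betti} is
\[x=\frac{tp^j}{j+1}=\frac s{j+1}\lambda p^{k-1+i}=\Theta(x_*),\qquad\text{where }x_*=\lambda p^k=\frac{\delta D}k.\]
We have $x_*=\Omega((\log n)^{0.98})$ and $x_*=O(\log n)$. In particular $j\leq x^2$, so the theorem applies. It bounds the expected Betti number of the link by
\[p^{-\binom{j+1}2}\,\frac{((j+1)x)^j}{j!}\,\exp\big(-c'x_*\min\{s,x_*^{1/20}\}\big)\]
for a constant $c'>0$.

Now $up^k\geq p^m$ and $\binom{s+1}2-\binom{j+1}2=O(s)$. So the expected contribution of a given triple $(i,\rho,s)$ is at most
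\[\mu\exp\Big(O\big(s(m+\log k)\big)-c'x_*\min\{s,x_*^{1/20}\}\Big).\]
The second term in the exponent dominates, because $m+\log k=O((\log n)^{0.02})$ while
\[x_*\min\{s,x_*^{1/20}\}\geq\frac{s\,x_*^{21/20}}k=\Omega\big(s(\log n)^{0.029}\big).\]
Thus each of the at most $4k(m+1)^3$ triples contributes at most $\mu\exp(-c'x_*/2)$.
\end{proof}

Call $\sigma\in\Sigma$ \emph{special} if its set of common neighbors in $G$ is exactly $V(L)$, so that $\lk_X(\sigma)=L$.

\begin{lemma}\label{lem:section}
There is a set $\Sigma_1\subseteq\Sigma$, determined by $G'$, with $|\Sigma\setminus\Sigma_1|\leq(m+1)^3\beta$ and the following property. If $\Sigma_0\subseteq\Sigma_1$ consists of special cliques, then $\tH_i(L;\Z_{(\ell)})^{\Sigma_0}$ is a direct summand of $\tH_{i+k}(X;\Z_{(\ell)})$ for every $i$.
\end{lemma}
\begin{proof}
Take all chain complexes over $\Z_{(\ell)}$, and let $P$ be $\tC(L)$ shifted up by $k$. There is an exact sequence of free complexes
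\[0\to\tC(K)\to\tC(X')\to P^\Sigma\to0,\]
which remains exact after applying $\Hom(P,-)$. A vector $z\in\Z_{(\ell)}^\Sigma$ defines a chain map $P\to P^\Sigma$ whose $\sigma$-component is multiplication by $z_\sigma$. This is a $0$-cycle of $\Hom(P,P^\Sigma)$. The connecting homomorphism therefore gives a linear map
\[\omega\colon\Z_{(\ell)}^\Sigma\to\mathcal O:=H_{-1}\big(\Hom(P,\tC(K))\big),\]
and if $\omega(z)=0$ then the chain map defined by $z$ lifts to a chain map $P\to\tC(X')$.

By the universal coefficient theorem,
\[\dim(\mathcal O\otimes\F_\ell)\leq\sum_{d=k-1}^{k+2}\tb_{d-k}(L;\F_\ell)\,\tb_{d-1}(K;\F_\ell)\leq(m+1)^3\beta.\]
Since $\Z_{(\ell)}$ is a local principal ideal domain, $\mathcal O$ and all its submodules are generated by at most $(m+1)^3\beta$ elements. This applies in particular to the image of $\omega$. So the image of $\ker\omega$ in $\F_\ell^\Sigma$ has codimension at most $(m+1)^3\beta$, and it projects onto $\F_\ell^{\Sigma_1}$ for some set of coordinates $\Sigma_1$ of the required size. By Nakayama's lemma, $\ker\omega$ projects onto $\Z_{(\ell)}^{\Sigma_1}$.

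Now let $\Sigma_0\subseteq\Sigma_1$ consist of special cliques. The faces of $X$ containing $\sigma\in\Sigma_0$ are exactly the sets $\rho\cup\sigma$ with $\rho\in L$. Dividing out all faces that contain no member of $\Sigma_0$ therefore gives a chain map $\tC(X)\to P^{\Sigma_0}$, which extends the projection $\tC(X')\to P^{\Sigma_0}$. For each $\sigma\in\Sigma_0$ choose a vector in $\ker\omega$ whose restriction to $\Sigma_1$ is the indicator of $\sigma$, and lift the corresponding chain map. Together these lifts give a chain map $P^{\Sigma_0}\to\tC(X')\subseteq\tC(X)$ that is a section of $\tC(X)\to P^{\Sigma_0}$. Taking homology proves the lemma.
\end{proof}

It remains to show that many cliques of $\Sigma_1$ are special. For the next computation we condition on the sets $V(L)$, $U_i$, and $V_i$. Let $n'$ be the number of vertices outside $V(L)\cup U\cup V$. The pairs between $U$ and these vertices are independent of $G'$, and so are the hidden pairs.

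For $\sigma\in\Sigma$ let $C_\sigma$ be the set of hidden pairs $\{v,\sigma_i\}$ such that $v\in(U_i\cup V_i)\setminus\{\sigma_i\}$ is adjacent in $G'$ to all of $\sigma\setminus\{\sigma_i\}$. The clique $\sigma$ is special exactly when no pair of $C_\sigma$ is an edge and none of the $n'$ outside vertices is adjacent to all of $\sigma$. Given $G'$, this has probability
\[\pi_\sigma=(1-p^k)^{n'}(1-p)^{|C_\sigma|}.\]
If $|\sigma\cap\sigma'|=a$, then both cliques are special with conditional probability $\pi_\sigma\pi_{\sigma'}\kappa(\sigma,\sigma')$, where
\begin{equation}\label{eq:kappa}
\kappa(\sigma,\sigma')=\left(\frac{1-2p^k+p^{2k-a}}{(1-p^k)^2}\right)^{n'}(1-p)^{-|C_\sigma\cap C_{\sigma'}|}\geq1.
\end{equation}

\begin{lemma}\label{lem:second}
$\E\sum_{\sigma,\sigma'\in\Sigma}\kappa(\sigma,\sigma')\leq(1+n^{-\epsilon/3})\mu^2$.
\end{lemma}
\begin{proof}
Fix two transversals $\sigma,\sigma'$ of $U_1,\dots,U_k$ sharing $a$ vertices, and condition on both being cliques. The first factor in \eqref{eq:kappa} is at most $\exp((1+o(1))Dp^{k-a})$.

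Pairs in $C_\sigma\cap C_{\sigma'}$ arise in two ways. If $\sigma_i=\sigma_i'$, then a pair $\{v,\sigma_i\}$ belongs to both sets only if $v$ is adjacent to the $2k-a-1$ vertices of $(\sigma\cup\sigma')\setminus\{\sigma_i\}$. If $\sigma_i\neq\sigma_i'$, then the only candidate is $\{\sigma_i,\sigma_i'\}$, and it requires $\sigma_i'$ to be adjacent to the $k-a-1$ vertices of $\sigma\setminus(\sigma'\cup\{\sigma_i\})$. These necessary conditions involve disjoint sets of pairs, none of them inside $\sigma$ or $\sigma'$. So they are independent, and the second factor in \eqref{eq:kappa} has expectation at most
\[\exp\Big(\frac p{1-p}\big(3\delta np^{2k-a-1}+kp^{k-a-1}\big)\Big)=\exp\big(o(D)\,p^{k-a}\big).\]
It follows that
\[\frac1{\mu^2}\,\E\sum_{\sigma,\sigma'\in\Sigma}\kappa(\sigma,\sigma')\leq\sum_{a=0}^k\binom kau^{-a}p^{-\binom a2}\exp\big((1+o(1))Dp^{k-a}\big).\]

The term $a=0$ is $1+O(D^2/n)$. For $a\geq1$, the bounds $u=n^{1-o(1)}$ and $p^{-k}\leq n$ give
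\[\binom kau^{-a}p^{-\binom a2}\leq n^{-(1/2-o(1))a}.\]
For large $k$ we have $p^{k-a}\leq a/k$ at $a=1$ and $a=k$, and hence for all $1\leq a\leq k$ by convexity. Also $D\leq(1-\epsilon)\Phi=(1-\epsilon+o(1))\frac k2\log n$. So the $a$th term is at most $n^{-(\epsilon/2-o(1))a}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:links}]
Since $\kappa\geq1$ and $\E|\Sigma|^2\geq\mu^2$, Lemma~\ref{lem:second} gives
\begin{equation}\label{eq:variances}
\operatorname{Var}|\Sigma|\leq n^{-\epsilon/3}\mu^2\qquad\text{and}\qquad\E\sum_{\sigma,\sigma'\in\Sigma}\big(\kappa(\sigma,\sigma')-1\big)\leq n^{-\epsilon/3}\mu^2.
\end{equation}
Given that $\sigma\in\Sigma$, the variable $|C_\sigma|$ is binomial with mean at most $3\delta D/p$. By the Chernoff bound it exceeds $21\delta D/p$ with probability at most $e^{-\delta D}$.

Let $\Sigma_2$ be the set of $\sigma\in\Sigma_1$ with $|C_\sigma|\leq21\delta D/p$. This set is determined by $G'$. Apply Chebyshev's inequality to $|\Sigma|$, and Markov's inequality to $|\Sigma\setminus\Sigma_2|$ using Lemmas~\ref{lem:obstruction} and~\ref{lem:section}. We find that $|\Sigma_2|\geq\mu/2$ except with probability $O(\exp(-(\log n)^{0.8}))$.

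Let $Z$ be the sum of $1/\pi_\sigma$ over the special cliques $\sigma\in\Sigma_2$. Given $G'$, it has mean $|\Sigma_2|$ and variance $\sum_{\sigma,\sigma'\in\Sigma_2}(\kappa(\sigma,\sigma')-1)$. Since $\kappa\geq1$ on all of $\Sigma\times\Sigma$, \eqref{eq:variances} implies
\[\E(Z-|\Sigma_2|)^2\leq n^{-\epsilon/3}\mu^2.\]
Hence $Z\geq\mu/4$ with probability at least $1-\exp(-\sqrt{\log n})$.

Every $\sigma\in\Sigma_2$ has $\pi_\sigma\geq\exp(-D-O(\delta D))$, and $\delta D=O((\log n)^{1.99})$. By \eqref{eq:mu}, when $Z\geq\mu/4$ the number of special cliques in $\Sigma_2$ is at least
\[\frac\mu4\min_{\sigma\in\Sigma_2}\pi_\sigma\geq\exp\big(\Phi-D-C(\log n)^{1.99}\big)\]
for a suitable constant $C$. Lemma~\ref{lem:section} completes the proof.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:betti} also bounds how low the homology can reach. Take $t=n$ and $np^j\geq(\log n)^3$. Then the expected Betti number is at most $\exp(-\Omega((\log n)^{2.1}))$, while $X_n$ has exactly $n$ vertices with probability $\Omega(n^{-1/2})$. Combining this with Theorem~\ref{thm:main}, over any fixed field the lowest degree of nonzero reduced homology of $X(n,p)$ lies with high probability between
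\[\log_{1/p}n-3\log_{1/p}\log n-O(1)\qquad\text{and}\qquad\log_{1/p}n-2\log_{1/p}\log n+O(1).\]
We expect that the second value is correct and that maximal cliques are the only obstruction.

\begin{conjecture}
Fix $p,\epsilon\in(0,1)$. With high probability $\tH_{k-1}(X(n,p);\Z)=0$ for every $k$ with $np^k\geq(1+\epsilon)\Phi$.
\end{conjecture}

There is also a consequence in group theory. Avramidi, Okun, and Schreve \cite{AOS} showed that, over any field, the homology growth of a right-angled Artin group along residual chains of finite index normal subgroups is given by the reduced Betti numbers of its flag complex. So Theorem~\ref{thm:main} implies that, for almost every graph on $n$ vertices, the mod $\ell$ homology growth of the associated group differs from its rational homology growth for every prime $\ell\leq\exp((\log n)^{0.01})$.

Several questions are left open here.
\begin{itemize}
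\item Can the lower limit in \eqref{eq:range} be replaced by $(\log n)^{1+\epsilon}$? Then torsion would occur in nearly all degrees between the maximal clique threshold and the degree with the most faces.
\item What is the smallest prime that does not divide $|T(X)|$?
\item Is there a torsion burst at $p=cn^{-1/d}$ for fixed $d$, as suggested in \cite{N21}? Our argument does not address this. It relies on a range of consecutive clique sizes for which cycles are plentiful and some cliques still have very small links, and that range is absent when $p$ is a negative power of $n$.
\end{itemize}

\end{document}
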